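\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dR}{\mathbb R}
\newcommand{\dE}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tls}{{\rm t}_{\textsc{ls}}}
\newcommand{\tmix}{{\rm t}_{\textsc{mix}}}
\newcommand{\ts}{{\rm t}_\star}
\title{Cutoff for Zero-Range processes beyond the mean-field case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Zero-Range process with $m$ particles on an arbitrary weighted graph, with site-dependent rates whose increments are bounded away from $0$ and $\infty$. We show that the width of its mixing window is bounded independently of $m$, by a constant times the spectral-profile estimate for the mixing time of one particle. At positive density, this yields cutoff on every sequence of $n$-vertex graphs whose log-Sobolev constant is $o(\log n)$ times the relaxation time, including tori and hypercubes. On $\dZ_N^d$ the window is $O(N^2)$, and for homogeneous rates the cutoff occurs at the time predicted by the linearized hydrodynamic equation. The main step is to show that the dynamics regularizes every density. This follows from a parabolic Harnack inequality of Krylov--Safonov type, which we prove on all finite graphs.
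\end{abstract}
\tableofcontents

\section{Introduction}
Log-Sobolev inequalities often identify the order of magnitude of a mixing time. The \emph{cutoff phenomenon} is a finer statement: the distance to equilibrium falls from near $1$ to near $0$ over a negligible fraction of that time. For non-negatively curved diffusions, Salez \cite{Sal} derived a sharp cutoff criterion from two properties, the chain rule and the sub-commutation of the semi-group with the gradient. For interacting particle systems, both usually fail.

Salez, Tikhomirov and Youssef \cite{STY} showed that the chain rule survives on \emph{regular} functions, and that a general function can be made regular at a logarithmic price. They deduced a log-Sobolev inequality for the Zero-Range Process (ZRP) on any graph, with a loss that grows with the number of particles. We show here that the ZRP regularizes its own density, in a time that does not depend on the number of particles. From then on, both missing properties hold up to a factor $2$, and cutoff follows.

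\subsection{Setup}
Fix $m\ge1$, $n\ge2$ and an irreducible symmetric stochastic matrix $G$ on $[n]$. The ZRP is the Markov chain $(X_t)$ on $\cX:=\{x\in\dZ_+^n\colon \sum_i x_i=m\}$ with generator
\[
(QF)(x):=\sum_{i,j}r_i(x_i)G_{ij}\left(F(x+e_j-e_i)-F(x)\right),
\]
where $(e_i)$ is the canonical basis. As in \cite{STY}, we assume throughout that $r_i(0)=0$ and
\begin{equation}\label{rates}
0<\delta\le r_i(k+1)-r_i(k)\le\Delta\qquad (i\in[n],\ k\ge0).
\end{equation}
The letters $c,C$ denote positive constants that depend only on $(\delta,\Delta)$ and may change from line to line. The semi-group $(P_t)$ is reversible with respect to the law
$\pi(x)\propto\prod_i\prod_{k=1}^{x_i}r_i(k)^{-1}$. We write $\EE$ for expectation under $\pi$, and $\dE$ for expectation along the process. We also set $\cE(F,F'):=-\EE[FQF']$ and $\Ent(f):=\EE[f\log f]$ for a probability density $f$. The mixing time is
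\[
\tmix(\varepsilon):=\inf\Big\{t\ge0\colon\max_{x}\|P_t(x,\cdot)-\pi\|_{\textsc{tv}}\le\varepsilon\Big\},\qquad \tmix:=\tmix(1/2).
\]
A sequence of processes has \emph{cutoff} if $\tmix(\varepsilon)\sim\tmix$ for every fixed $\varepsilon\in(0,1)$.

The geometry will enter through one parameter. Equip $\dR^n$ with the scalar product and the norms $\|\cdot\|_p$ of the uniform probability measure. Let $L:=I-G$, let $\gamma$ be its smallest non-zero eigenvalue, and put
\[
\cD(h):=\langle h,Lh\rangle,\qquad q(h):=\cD(h)/\|h\|_2^2.
\]
We define
\[
K(\kappa):=\sup\left\{\log\frac{\|w\|_2}{\|w\|_1}\colon w\ge0,\ w\neq0,\ q(w)\le\kappa\right\},
\qquad
\ts:=\int_\gamma^\infty\frac{1+K(\kappa)}{\kappa^2}\,d\kappa .
\]
This is a form of the spectral-profile bound \cite{GMT} on the uniform mixing time of a single random walker. Let $\tls(G)$ be the best constant $t$ in the one-particle log-Sobolev inequality $\langle w^2,\log(w^2/\|w\|_2^2)\rangle\le t\,\cD(w)$. We have $2K(\kappa)\le\log n$, and Jensen's inequality gives $2K(\kappa)\le\kappa\,\tls(G)$. Therefore
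\begin{equation}\label{tstar}
1\le\gamma\ts\le1+\frac{\log n}{2},\qquad
\gamma\ts\le1+\frac{\gamma\tls(G)}2\left(1+\log_+\frac{\log n}{\gamma\tls(G)}\right).
\end{equation}

\subsection{Main result}
\begin{theorem}[Width of the mixing window]\label{th:main}
For every $G$, every $m$ and every $\varepsilon\in(0,1/2)$,
\[
\tmix(\varepsilon)-\tmix(1-\varepsilon)\ \le\ C\ts+\frac{3}{\delta\gamma}\log\frac1\varepsilon .
\]
\end{theorem}
The right-hand side does not involve $m$. Nothing is assumed about the degrees, symmetries or curvature of $G$, and the rates may vary arbitrarily from site to site.

To our knowledge, earlier cutoff results for the ZRP concern the complete graph \cite{MS,HS2,Tr}, apart from cases that reduce to independent walkers or to the exclusion process. Cutoff for the latter was proved on the segment by Lacoin \cite{La}, and general geometries are treated in recent work of Hermon, Kozma and Salez \cite{HKS}. In that model the mean occupation numbers solve a closed linear equation. A linear equation is also available for the one-dimensional interfaces of \cite{CLL}. The ZRP has no such closure, and its hydrodynamic limit is non-linear.

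\subsection{Application to general geometries}
To deduce cutoff, we must compare the window with the mixing time itself.
\begin{theorem}[Order of the mixing time]\label{th:order}
We always have
\[
\tmix\ \le\ \frac{\log m}{2\delta\gamma}+C\ts .
\]
If $m\le n^{3/2}$, we also have $\tmix\ge c\gamma^{-1}\log m-C\ts$.
\end{theorem}
In particular $\tmix\le C\gamma^{-1}\log(mn)$ on every graph, whereas the log-Sobolev inequality of \cite{STY} gives $C\gamma^{-1}\log^2(mn)$. Theorems \ref{th:main} and \ref{th:order} imply cutoff as soon as $m\le n^{3/2}$ and $\gamma\ts=o(\log m)$. With (\ref{tstar}), we obtain the following criterion.

\begin{corollary}[Cutoff from a one-particle log-Sobolev inequality]\label{co:LSI}
Fix $\delta,\Delta$ and let $n\to\infty$ with $m\asymp n$. If $\gamma\,\tls(G)=o(\log n)$, then the ZRP has cutoff, at a time of order $\gamma^{-1}\log n$.
\end{corollary}
Every $G$ satisfies $\gamma\,\tls(G)=O(\log n)$, so the hypothesis only asks that this general bound is not saturated. On hypercubes and tori, $\gamma\,\tls(G)$ is bounded. For simple random walk on regular graphs of bounded degree, the main theorem of \cite{STY} allows one to replace $\tls(G)$ by the modified log-Sobolev constant.

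\subsection{Application to tori}
Let $G$ be simple random walk on $\dZ_N^d$, with $d$ fixed and $N\to\infty$. Then $\gamma\asymp N^{-2}$. The Nash inequality \cite{DS} gives $K(\kappa)\le C_d\log(2+N^2\kappa)$, so that $\ts\asymp N^2$.

\begin{corollary}[Cutoff on tori]\label{co:tori}
For fixed $\delta,\Delta,\varepsilon$, we have $\tmix(\varepsilon)-\tmix(1-\varepsilon)=O(N^2)$, uniformly in $m$ and in the rates. If $m=O(N^d)$, cutoff occurs if and only if $m\to\infty$.
\end{corollary}
For the ``only if'' part, note that $\tmix=O(N^2)$ when $m$ is bounded. On the other hand, the spectral gap of $Q$ is at most $\Delta\gamma$ (Section \ref{sec:general}), so $\tmix(\varepsilon)\ge(\Delta\gamma)^{-1}\log\frac1{2\varepsilon}$.

When all sites have the same rate function $r$, we can locate the cutoff. Let $\varphi(\rho)$ be the value of $\varphi$ for which the law proportional to $\varphi^k/(r(1)\cdots r(k))$ on $\dZ_+$ has mean $\rho$. This function is the non-linearity in the hydrodynamic equation \cite{KL}.

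\begin{theorem}[Location of the cutoff]\label{th:loc}
Fix $d$ and $r$, and suppose that $m/N^d\to\rho\in(0,\infty)$. Then for every $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)\ \sim\ \frac{\log m}{2\varphi'(\rho)\,\gamma}.
\]
\end{theorem}

\begin{remark}[What is not covered]
On bounded-degree expanders at positive density, $\ts$ is of order $\gamma^{-1}\log n$, and our results do not decide whether cutoff occurs.
\end{remark}

\section{Proof of the main result}
By rescaling time, we assume from now on that $\delta=1$.

\subsection{Self-regularization}
We use a superscript $-$ for the system with $m-1$ particles. For $F\colon\cX\to\dR$ and $z\in\cX^-$, define $F^z\in\dR^n$ by $F^z_i:=F(z+e_i)$. We call $f\colon\cX\to(0,\infty)$ \emph{regular} if
\[
f^z_i\le2f^z_j\qquad\text{for all }z\in\cX^-\text{ and all }i,j\in[n].
\]
This is $2$-regularity in the sense of \cite{TY,STY} for the mean-field chain: the sites $i$ and $j$ need not be adjacent in $G$.

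We recall the classical construction of a second-class particle. Let $(\zeta_t)$ be the ZRP on $\cX^-$, and let $a_t$ be the diagonal matrix with entries $r_i(\zeta_t(i)+1)-r_i(\zeta_t(i))\in[1,\Delta]$. Given $\zeta$, let $(\xi_t)$ be a walk on $[n]$ with time-dependent generator $-a_tL$. Then $\zeta_t+e_{\xi_t}$ is the ZRP on $\cX$. If $U_t$ denotes the conditional transition matrix of $\xi$ over $[0,t]$, this reads
\begin{equation}\label{rep}
(P_tF)^z=\dE_z\big[U_tF^{\zeta_t}\big].
\end{equation}
Let us call \emph{solution} any continuous path $(h_t)_{t\ge0}$ in $\dR^n$ such that
\begin{equation}\label{pde}
\partial_th_t=-a_tLh_t,
\end{equation}
for some piecewise constant diagonal matrices $a_t$ with entries in $[1,\Delta]$. By the backward Kolmogorov equation, $U_th$ is the value at time $t$ of a solution started from $h$, the coefficients being read backwards in time.

\begin{theorem}[Harnack inequality]\label{th:harnack}
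There is a time $\tau=C\ts$ such that every solution with $h_0\ge0$ satisfies $\max h_t\le2\min h_t$ for all $t\ge\tau$.
\end{theorem}
Equation (\ref{pde}) is in non-divergence form and does not conserve mass. Harnack inequalities for such equations are due to Krylov and Safonov \cite{KS} in $\dR^d$, and to Kuo and Trudinger \cite{KT} on Euclidean meshes. Our proof uses the product form of $a_tL$ in place of Euclidean geometry.

By (\ref{rep}), Theorem \ref{th:harnack} shows that \emph{for any initial law, the density $f_t=P_tf_0$ of $X_t$ is regular for $t\ge\tau$}. Regular densities satisfy the following two estimates. In the second one, $\Gamma F(x):=\frac12\sum_yQ(x,y)(F(y)-F(x))^2$.

\begin{proposition}[Entropy decay]\label{pr:ent}
If $f$ is a regular density and $s\ge0$, then $P_sf$ is regular and
$\Ent(P_sf)\le\gamma^{-1}e^{-2\gamma s}\,\cE(f,\log f)$.
\end{proposition}

\begin{proposition}[Conditional Poincar\'e inequality]\label{pr:var}
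If $X_0$ has a regular density, then for all $F\colon\cX\to\dR$ and $s\ge0$,
\[
\dE\left[\Var(F(X_s)\mid X_0)\right]\le\frac2\gamma\,\dE\left[\Gamma F(X_s)\right].
\]
\end{proposition}

To conclude, we adapt the differential inequality between entropy and varentropy of \cite{Sal}; see \cite{PS1,PS2} for related cutoff criteria. We have no control on the fluctuations created before time $\tau$. However, $\tmix$ is a worst-case quantity, so we may condition on $X_\tau$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix an initial law, and set $H(t):=\Ent(f_t)$ and $t_0:=\tmix(1-\varepsilon)+\tau$. Let $t\ge t_0$ and $Z:=\log f_t(X_t)$, so that $\dE[Z]=H(t)$. Since $f_t$ is regular,
\[
\EE[f_t\,\Gamma\log f_t]\le2\cE(f_t,\log f_t)=-2H'(t).
\]
Proposition \ref{pr:var}, applied from time $\tau$, thus gives $\dE[\Var(Z\mid X_\tau)]\le-4H'(t)/\gamma$.

Put $b:=\log(2/\varepsilon)$. Markov's inequality gives $\pi(\log f_t\le b)\ge1-\varepsilon/2$. As $t-\tau\ge\tmix(1-\varepsilon)$, the event $\{Z\le b\}$ has conditional probability at least $\varepsilon/2$, whatever the value of $X_\tau$. By Chebyshev's inequality,
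\[
\dE[Z\mid X_\tau]\le b+\sqrt{2\Var(Z\mid X_\tau)/\varepsilon}.
\]
Taking expectations, we obtain
\[
(H(t)-b)_+^2\le-\frac8{\gamma\varepsilon}H'(t)\qquad(t\ge t_0).
\]
Integrating, $H(t_0+1/\gamma)\le b+8/\varepsilon\le9/\varepsilon$. Proposition \ref{pr:ent} with $s=0$ shows that $H'\le-\gamma H$ after time $\tau$. Hence $H\le2\varepsilon^2$ at time $t_0+\frac3\gamma(1+\log\frac1\varepsilon)$, and Pinsker's inequality ends the proof.
\end{proof}

\subsection{Regular densities (Propositions \ref{pr:ent} and \ref{pr:var})}
The spectral theorem and the Cauchy--Schwarz inequality show that $\|Lh\|_2^2\ge(\gamma\vee q(h))\cD(h)$. Every solution therefore satisfies
\begin{equation}\label{energy}
\frac{d}{dt}\cD(h_t)=-2\langle Lh_t,a_tLh_t\rangle\le-2\|Lh_t\|_2^2\le-2(\gamma\vee q(h_t))\,\cD(h_t).
\end{equation}
Write $|\nabla F|(z):=\sqrt{\cD(F^z)}$. As $\sqrt\cD$ is a semi-norm, (\ref{rep}) and (\ref{energy}) yield
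\begin{equation}\label{commute}
|\nabla P_sF|\le e^{-\gamma s}P^-_s|\nabla F|.
\end{equation}
The product form of $\pi$ gives $\pi(z+e_i)r_i(z_i+1)=\frac Rn\pi^-(z)$ for a constant $R$. Summing over $z$ and $i$ shows that $R=\EE[\sum_ir_i(x_i)]\le\Delta m$. As in \cite{HS1}, it follows that
\begin{equation}\label{dirichlet}
\cE(F,F')=R\,\EE^-\big[\langle F^z,LF'^z\rangle\big].
\end{equation}
By (\ref{commute}) and (\ref{dirichlet}), the spectral gap of $Q$ is at least $\gamma$.

Now let $f$ be a regular density, and put $f_s:=P_sf$, $g(z):=\min_if^z_i$ and $g_s:=P_s^-g$. Since $U_s$ is stochastic, (\ref{rep}) shows that
\begin{equation}\label{sandwich}
g_s(z)\le f_s(z+e_i)\le2g_s(z)\qquad\text{for all }z,i,s.
\end{equation}
In particular, $f_s$ is regular.

\begin{proof}[Proof of Proposition \ref{pr:ent}]
Let $J(s):=R\,\EE^-[|\nabla f_s|^2/g_s]$. By (\ref{dirichlet}) and (\ref{sandwich}),
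\[
J(s)/2\le\cE(f_s,\log f_s)\le J(s).
\]
By (\ref{commute}) and Cauchy--Schwarz, $|\nabla f_s|^2/g_s\le e^{-2\gamma s}P_s^-(|\nabla f|^2/g)$, so $J(s)\le e^{-2\gamma s}J(0)$. Hence $\cE(f_s,\log f_s)\le2e^{-2\gamma s}\cE(f,\log f)$. We conclude by integrating from $s$ to $\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:var}]
The change of variables behind (\ref{dirichlet}), together with (\ref{sandwich}), gives
\begin{equation}\label{weighted}
R\,\EE^-[g_u|\nabla F|^2]\le\EE[f_u\Gamma F]\le2R\,\EE^-[g_u|\nabla F|^2]
\end{equation}
for all $F$ and $u\ge0$. Using (\ref{commute}) and the reversibility of $P^-$, we get
\begin{align*}
\dE\left[\Var(F(X_s)\mid X_0)\right]&=2\int_0^s\EE[f_u\,\Gamma P_{s-u}F]\,du\\
&\le4R\int_0^se^{-2\gamma(s-u)}\,\EE^-\big[g_uP^-_{s-u}|\nabla F|^2\big]du
\ \le\ \frac{2R}\gamma\,\EE^-[g_s|\nabla F|^2].
\end{align*}
The first inequality in (\ref{weighted}) completes the proof.
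\end{proof}

\subsection{The Harnack inequality (Theorem \ref{th:harnack})}
The propagator of (\ref{pde}) is stochastic. Thus the comparison principle holds, $\min h_t$ is non-decreasing and $\max h_t$ is non-increasing. By (\ref{energy}), we have $-\frac d{dt}\sqrt{\cD(h_t)}\ge\sqrt\gamma\,\|Lh_t\|_2$, while $\|\partial_th_t\|_2\le\Delta\|Lh_t\|_2$. So $h_t$ converges to a constant $h_\infty$, and
\begin{equation}\label{limit}
\|h_t-h_\infty\|_2\le\Delta\sqrt{\cD(h_t)/\gamma}.
\end{equation}
Our strategy is to bound $h_\infty$ from below. This limits how far the energy can decay while $q(h_t)$ is large, and hence how long $q(h_t)$ can remain large.

For $j\ge0$, put $\kappa_j:=2^j\gamma$ and $K_j:=1+K(\kappa_j)$. Since $K$ is non-decreasing,
\begin{equation}\label{sum}
\sum_{j\ge0}K_j/\kappa_j\le2\ts.
\end{equation}
We start with standard facts about the heat flow with constant coefficients.

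\begin{lemma}\label{lm:heat}
For non-zero $w\ge0$ and $s>0$, we have $q(e^{-sL}w)\le K(q(w))/s$. Moreover, all entries of $e^{-10\ts L}$ lie in $[\frac1{2n},\frac3{2n}]$.
\end{lemma}
\begin{proof}
Let $v_s:=e^{-sL}w$. By log-convexity, $q(v_s)=-\frac d{ds}\log\|v_s\|_2$ is non-increasing. Since $\|v_s\|_2\ge\|w\|_1$, its integral is at most $K(q(w))$. This proves the first claim.

In particular, once $q(v_s)\le\kappa_j$, it takes time at most $2K_j/\kappa_j$ to reach $q(v_s)\le\kappa_j/2$. So $q(v_{4\ts})\le\gamma/2$ by (\ref{sum}). For $w=ne_i$, this gives $\|v_{4\ts}-1\|_2\le1$, and then $\|v_{5\ts}-1\|_2\le1/e$. Finally, $ne^{-10\ts L}(i,k)-1$ is the scalar product of two such centered vectors.
\end{proof}

We next build barriers by solving obstacle problems. They play a role similar to that of the smallest regular majorant in \cite{TY,STY}.

\begin{lemma}[Upper barrier]\label{lm:upper}
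Every solution satisfies, for all $u\ge0$,
\[
\max h_{u+10\ts}-\min h_{u+10\ts}\le5e^{10\Delta\gamma\ts}\sqrt{\cD(h_u)/\gamma}.
\]
\end{lemma}
\begin{proof}
Subtracting a constant, we may assume that $h_u$ has mean zero. Let $w$ minimize $\cD(w)+\gamma\|w\|_2^2$ subject to $w\ge h_u$. Then $(L+\gamma)w\ge0$, hence $w\ge0$. Comparison with $h_u$ gives $\gamma\|w\|_2^2\le2\cD(h_u)$. The vector $v_s:=e^{\Delta\gamma s}e^{-sL}w$ also satisfies $(L+\gamma)v_s\ge0$, so
\[
\partial_sv_s+a_{u+s}Lv_s=\Delta\gamma v_s+(a_{u+s}-I)Lv_s\ge0 .
\]
Thus $h_{u+s}\le v_s$, and Lemma \ref{lm:heat} gives $h_{u+10\ts}\le\frac32e^{10\Delta\gamma\ts}\sqrt{2\cD(h_u)/\gamma}$. The same bound holds for $-h$.
\end{proof}

Put $B_j:=\gamma\ts+K_0+\dots+K_j$. By (\ref{sum}), we have $B_0\le3\gamma\ts$ and $\sum_jB_j/\kappa_j\le6\ts$.

\begin{lemma}[Lower barrier]\label{lm:lower}
Let $h$ be a solution and $j\ge0$. Suppose that $h_u\ge v\ge0$ for some $u\ge0$ and some $v\ne0$ with $q(v)\le\kappa_j/2$. Then $h_\infty\ge e^{-CB_j}\|v\|_2$.
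\end{lemma}
\begin{proof}
Let $w$ minimize $\cD(w)-\kappa_j\|w\|_2^2$ subject to $0\le w\le v$. Comparison with $v$ gives $\|w\|_2^2\ge\|v\|_2^2/2$. Moreover,
\[
Lw\le\kappa_jw .
\]
Where $w_i>0$, this is the first-order condition for decreasing $w_i$. Where $w_i=0$, it holds because $w\ge0$. Consequently $q(w)\le\kappa_j$, and so $\|w\|_1\ge e^{-K_j}\|v\|_2$.

The vector $v_s:=e^{-\Delta\kappa_js}e^{-sL}w$ also satisfies $Lv_s\le\kappa_jv_s$, so
\[
\partial_sv_s+a_{u+s}Lv_s=-\Delta\kappa_jv_s+(a_{u+s}-I)Lv_s\le0 .
\]
Thus $h_{u+s}\ge v_s$. If $j=0$, we take $s=10\ts$, and Lemma \ref{lm:heat} gives $h_\infty\ge\frac12e^{-10\Delta\gamma\ts}\|w\|_1$. If $j\ge1$, we take $s=4K_j/\kappa_j$. Then $q(v_s)\le\kappa_{j-1}/2$ by Lemma \ref{lm:heat}, and $\|v_s\|_2\ge\|v_s\|_1\ge e^{-(4\Delta+1)K_j}\|v\|_2$. We conclude by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:harnack}]
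Assume $h_0\ne0$, and let $u_j$ be the first time at which $q(h_t)\le\kappa_j/2$. Since $q\le2$, we have $u_j=0$ for large $j$. Whenever $u_j<\infty$, Lemma \ref{lm:lower} with $v=h_{u_j}$ shows that $h_\infty>0$ and, as $j\le B_j$,
\begin{equation}\label{budget}
\cD(h_{u_j})\le\gamma\,e^{CB_j}h_\infty^2 .
\end{equation}
Let $j\ge1$ and $t\in[u_j,u_{j-1})$. On this interval $q(h_t)>\kappa_j/4\ge\gamma/2$. By (\ref{limit}), (\ref{energy}) and (\ref{budget}),
\[
h_\infty\le\|h_t\|_2+\Delta\sqrt{\cD(h_t)/\gamma}\le(\Delta+2)\sqrt{\cD(h_t)/\gamma}\le e^{CB_j-\kappa_j(t-u_j)/4}\,h_\infty .
\]
Hence $u_{j-1}-u_j\le CB_j/\kappa_j$, and summing over $j$ gives $u_0\le C\ts$.

Using (\ref{budget}) and (\ref{energy}) again, we get $\cD(h_{u_0+s})\le\gamma e^{C\gamma\ts-2\gamma s}h_\infty^2$. Take for $s$ a large multiple of $\ts$. Lemma \ref{lm:upper} then gives $\max h_t-\min h_t\le h_\infty/2$ for all $t\ge u_0+s+10\ts$. Since $h_\infty\le\max h_t$, the theorem follows.
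\end{proof}

\section{Locating the cutoff}
For $\psi\in\dR^n$, let $\Phi_\psi(x):=\sum_i\psi_i(x_i-\EE[x_i])$. Then $\Phi_\psi^z$ equals $\psi$ up to an additive constant. For a regular density $f$, the identity $\EE[f\sum_ir_i(x_i)]=\frac Rn\sum_i\EE^-[f_i^z]$ shows that $m/2\le R\,\EE^-[g]\le\Delta m$. So (\ref{weighted}) gives
\begin{equation}\label{linear}
\tfrac12m\,\cD(\psi)\le\EE[f\,\Gamma\Phi_\psi]\le2\Delta m\,\cD(\psi).
\end{equation}
Both of our lower bounds rest on the following observation.

\begin{lemma}\label{lm:test}
Let $L\psi=\gamma\psi$ and $\|\psi\|_2=1$. If $\dE[\Phi_\psi(X_t)^2]>44\Delta m$ for some initial law and some $t\ge\tau$, then $\tmix\ge t-\tau$.
\end{lemma}
\begin{proof}
Let $b(y)$ and $v(y)$ be the mean and variance of $\Phi_\psi$ under $P_{t-\tau}(y,\cdot)$. Proposition \ref{pr:var} and (\ref{linear}) give $\dE[v(X_\tau)]\le4\Delta m$, so $\dE[b(X_\tau)^2]>40\Delta m$. Also, $\Var_\pi(\Phi_\psi)\le\cE(\Phi_\psi,\Phi_\psi)/\gamma\le\Delta m$. Some $y$ therefore satisfies $b(y)^2>8(v(y)+\Var_\pi(\Phi_\psi))$. Chebyshev's inequality with threshold $b(y)/2$ then gives $\|P_{t-\tau}(y,\cdot)-\pi\|_{\textsc{tv}}>1/2$.
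\end{proof}

\subsection{General geometries (Theorem \ref{th:order})}\label{sec:general}
\paragraph{Upper bound.}
Any two states differ by at most $m$ relocations of a particle, so a regular density is at most $2^m$. Hence $\Ent(f_\tau)\le m$, and $\cE(f_u,\log f_u)\le\gamma m$ for some $u\in[\tau,\tau+1/\gamma]$. Proposition \ref{pr:ent} gives $\Ent(f_{u+s})\le me^{-2\gamma s}$, and we conclude by Pinsker's inequality.

\paragraph{Lower bound.}
Let $\psi$ be as in Lemma \ref{lm:test}, and $\Phi:=\Phi_\psi$. Lemma \ref{lm:heat} gives $\|\psi\|_\infty\le e^{10\gamma\ts}$. We measure the influence of one particle by
\[
\theta_t(z):=\langle\psi,(P_t\Phi)^z\rangle=\dE_z[\langle\psi,U_t\psi\rangle].
\]
By (\ref{dirichlet}), $\EE^-[\theta_t]=\cE(\Phi,P_t\Phi)/\cE(\Phi,\Phi)$. This is the Laplace transform of a probability measure on the non-zero eigenvalues of $-Q$. Up to an additive constant, $(Q\Phi)^z=-\gamma a_0\psi$, so the mean of this measure is at most $\Delta\gamma$. Hence the spectral gap of $Q$ is at most $\Delta\gamma$, and by Jensen's inequality,
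\begin{equation}\label{influence}
\max_z\theta_t(z)\ge e^{-\Delta\gamma t}.
\end{equation}
The next lemma shows that this influence persists when many particles are moved.

\begin{lemma}\label{lm:holder}
There is $\beta>0$, depending only on $\Delta$, such that if $\sum_i|z_i-z'_i|\le2k$, then
\[
|\theta_t(z)-\theta_t(z')|\le C\sqrt{\gamma t}\,\|\psi\|_\infty(k/n)^\beta .
\]
\end{lemma}
\begin{proof}
Write $N_p(v):=(\int_0^t\|v_s\|_p^p\,ds)^{1/p}$. We use Lamberton's maximal regularity theorem \cite{Lam}: if $-\mathcal L$ generates a symmetric Markov semi-group, $1<p<\infty$ and $v_0=0$, then
\[
N_p(\mathcal Lv)\le A_p\,N_p(\partial_sv+\mathcal Lv).
\]
The constant $A_p$ can be taken to depend only on $p$, as one sees by rescaling time and forming direct sums. An integration by parts shows that $A_2=1$ is admissible. By interpolation, we can fix $p>2$ with $A_p(\Delta-1)\le\Delta-\frac12$. This perturbation argument of Meyers type is also used in \cite{CDF}.

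Let $h'=\psi+v$ be a solution started from $\psi$, with coefficients $a'$. Then
\[
\partial_sv+\Delta Lv=(\Delta I-a')Lv-\gamma a'\psi .
\]
Applying the above inequality with $\mathcal L=\Delta L$ and absorbing the first term on the right, we find $N_p(Lh')\le C\gamma t^{1/p}\|\psi\|_\infty$.

Since the rates are increasing, the basic coupling of the processes started from $z$ and $z'$ does not increase their $\ell^1$ distance. The associated coefficients $a,a'$ thus differ on at most $2k$ sites at any time. Let $h,h'$ be the corresponding solutions started from $\psi$, and $w:=h-h'$. Then $\partial_sw=-aLw-(a-a')Lh'$, whence $\frac d{ds}\cD(w_s)\le\frac12\|(a_s-a'_s)Lh'_s\|_2^2$. By H\"older's inequality,
\[
\gamma\langle\psi,w_t\rangle^2\le\cD(w_t)\le C(kt/n)^{1-2/p}N_p(Lh')^2\le C(k/n)^{1-2/p}\,t\gamma^2\|\psi\|_\infty^2 .
\]
The claim follows with $\beta=\frac12-\frac1p$.
\end{proof}

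Take $k:=\lceil m^{3/5}\rceil$, so that $k/n\le2m^{-1/15}$, and $t:=c\gamma^{-1}\log m$ with $c$ small. We may assume that $t\ge C\ts$ with $C$ large, since otherwise there is nothing to prove. Then $t\ge\tau$, $\|\psi\|_\infty\le m^c$, and $m$ is large. By (\ref{influence}) and Lemma \ref{lm:holder}, there is $z_\star$ such that $\theta_t\ge\frac12m^{-\Delta c}$ within $\ell^1$ distance $2k$ of $z_\star$.

Keep $m-k$ particles of $z_\star$, and add $k$ independent particles with law proportional to $\psi_-$. Replace the latter, one at a time, by independent particles with law proportional to $\psi_+$. Since $\|\psi_+\|_1=\|\psi_-\|_1\le\frac12$, each replacement increases the mean of $P_t\Phi$ by at least $m^{-\Delta c}$. Some $x$ therefore satisfies $|P_t\Phi(x)|\ge\frac12m^{3/5-\Delta c}$. For $c$ small and $m$ large, Lemma \ref{lm:test} applies and gives $\tmix\ge t-\tau$. \qed

\subsection{Tori (Theorem \ref{th:loc})}
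We combine two classical ideas, the Boltzmann--Gibbs principle \cite{BR,KL} and a two-scale decomposition of entropy \cite{GOVW}, in the regime where the entropy is $o(n)$. In this section, $n=N^d$ is large, $\alpha:=\varphi'(\rho)$, and constants may also depend on $d,r,\rho$.

Fix a sequence $\varepsilon_N\to0$, and call a density \emph{tame} if it is regular and bounded by $e^{\varepsilon_Nn}$. The semi-group preserves this property. All estimates below are uniform over tame densities $f$. We write $\EE_f[\cdot]:=\EE[f\,\cdot]$ and
\[
H:=\Ent(f)+\log n,\qquad \mathcal I:=\gamma^{-1}\cE(f,\log f)+\log n .
\]
Proposition \ref{pr:ent} gives $H\le\mathcal I$. Let $\mu$ be the product law on $\dZ_+^n$ whose marginals are proportional to $\varphi(m/n)^k/(r(1)\cdots r(k))$. Then $\pi=\mu(\cdot\mid\cX)$, and $\mu(\cX)\asymp n^{-1/2}$ by the local limit theorem. So $f\pi$ has relative entropy at most $H$ with respect to $\mu$, and $f\pi\le e^{o(n)}\mu$. For a set of sites $b$, let $M_b:=\sum_{i\in b}x_i$.

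\begin{lemma}\label{lm:moderate}
Fix $A,v>0$. Let $\Xi=n^{-1/2}\sum_b\Xi_b$, where the sets $b$ are disjoint and of size at most $A$. Suppose that each $\Xi_b$ is a $\mu$-centered function of $(x_i)_{i\in b}$ with $|\Xi_b|\le A(1+M_b)$, and that $\Var_\mu(\Xi)\le v$. Then $\EE_f[\Xi^2]\le7vH$ for large $N$.
\end{lemma}
\begin{proof}
The $\Xi_b$ are independent under $\mu$, with bounded exponential moments. Chernoff's bound provides $c_0=c_0(A,v)>0$ such that $\mu(|\Xi|\ge y)\le2e^{-y^2/(3v)}$ for $0\le y\le c_0\sqrt n$. Thus $\exp((\Xi^2\wedge c_0^2n)/(6v))$ has $\mu$-mean at most $3$, and the entropy inequality gives $\EE_f[\Xi^2\wedge c_0^2n]\le6v(H+\log3)$. The remainder is exponentially small, because $\Xi^2=O(n)$ on $\cX$ and $f\pi\le e^{o(n)}\mu$.
\end{proof}

Partition the torus into boxes $b$ with side lengths in $[s,2s]$. Let $M:=(M_b)_b$ and $\bar f:=\EE[f\mid M]$. The proof of Proposition \ref{pr:ent} applies to the dynamics in which jumps between different boxes are suppressed. The smallest non-zero one-particle eigenvalue is then at least $cs^{-2}$, and the semi-group sends $f$ to $\bar f$ as time tends to infinity. Hence
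\begin{equation}\label{blocks}
\Ent(f)-\Ent(\bar f)\le Cs^2\gamma\,\mathcal I .
\end{equation}
Let $\psi_1,\psi_2,\ldots$ be the non-constant real Fourier modes, orthonormal and with eigenvalues $\gamma=\gamma_1\le\gamma_2\le\cdots$. Put
\[
Y_k:=n^{-1/2}\Phi_{\psi_k},\qquad W_k:=n^{-1/2}\sum_i\psi_k(i)V(x_i),
\]
where $V(j)$ is $r(j)-\alpha j$, centered under $\mu$. Then $QY_k=-\gamma_k(\alpha Y_k+W_k)$, and Lemma \ref{lm:moderate} gives $\EE_f[Y_k^2]\le CH$.

\begin{lemma}[Linearization]\label{lm:BG}
For each fixed $k$, we have $\EE_f[W_k^2]=o(\mathcal I)$.
\end{lemma}
\begin{proof}
We first recall the equivalence of ensembles. Consider the product law of density $\rho$, with one-site variance $\chi=\varphi(\rho)/\alpha$, and let $p_b$ be the law of $M_b$. For $i\in b$, the conditional mean of $r(x_i)$ given $M_b=j$ is $\varphi(\rho)p_b(j-1)/p_b(j)$. When $j-\rho|b|=O(|b|^{1/2})$, the local limit theorem with its first Edgeworth correction gives
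\[
p_b(j-1)/p_b(j)=1+\chi^{-1}(j/|b|-\rho)+o(|b|^{-1/2}).
\]
So the conditional mean of $|b|^{-1/2}\sum_{i\in b}V(x_i)$ given $M_b$ tends to $0$ in probability as $|b|\to\infty$. Being bounded in $L^4$, it also tends to $0$ in $L^2$.

Now fix $v>0$, and let $T_b:=\sum_{i\in b}\psi_k(i)V(x_i)$. Write $W_k=W'+W''$, where
\[
W'':=n^{-1/2}\sum_b\big(T_b-\mu[T_b\mid M_b]\big){\bf 1}_{M_b\le A}.
\]
By exchangeability and the previous paragraph, we can fix $s$ and then $A$ so that $\Var_\mu(W')\le v$ for large $N$. Lemma \ref{lm:moderate} gives $\EE_f[W'^2]\le7vH$.

Under $\pi(\cdot\mid M)$, the summands of $W''$ are independent, centered and bounded. Hoeffding's inequality, the conditional entropy inequality and (\ref{blocks}) yield
\[
\EE_f[W''^2]=O\big(1+\Ent(f)-\Ent(\bar f)\big)=O(1+\gamma\mathcal I)=o(\mathcal I).
\]
Since $v$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}[Entropy and low modes]\label{lm:twoscale}
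For every $\eta>0$, there is a fixed integer $\ell$ such that
\[
H\le C\sum_{k\le\ell}\EE_f[Y_k^2]+\eta\,\mathcal I+O(\log n).
\]
\end{lemma}
\begin{proof}
Take for $s$ a small multiple of $N$, so that the right-hand side of (\ref{blocks}) is at most $\eta\mathcal I/2$. The number of boxes is then bounded. Let $p_b$ now be the law of $M_b$ under $\mu$. Any admissible value of $M$ has $\pi$-probability at least $\prod_bp_b(M_b)$, so $\Ent(\bar f)\le-\sum_b\EE_f[\log p_b(M_b)]$. By exponential tilting and the local limit theorem,
\[
-\log p_b(j)\le C\,\frac{(j-|b|m/n)^2}{|b|}+\log n\qquad\text{if }\ \big|j/|b|-\rho\big|\le\rho/2 .
\]
The other values of $M_b$ have exponentially small probability under $f\pi$, and satisfy $-\log p_b(M_b)=O(n\log n)$. In terms of the orthonormal vectors $u_b:=\sqrt{n/|b|}\,{\bf 1}_b$, we obtain
\[
\Ent(\bar f)\le\frac Cn\sum_b\EE_f[\Phi_{u_b}^2]+O(\log n).
\]
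Write $u_b=u_b'+u_b''$, where $u'_b$ is the projection on the span of $1,\psi_1,\ldots,\psi_\ell$. Bessel's inequality gives $n^{-1}\sum_b\Phi_{u_b'}^2\le\sum_{k\le\ell}Y_k^2$. The remainders $u_b''$ are bounded for fixed $\ell$, and $\|u_b''\|_2\to0$ as $\ell\to\infty$, uniformly in $N$. By Lemma \ref{lm:moderate}, their total contribution is at most $H/2$ for large $\ell$, and it can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Apply Lemma \ref{lm:twoscale} with $\eta=1/(8\alpha)$. Split $\sum_{k\le\ell}\EE_f[Y_k^2]=S_1+S_2$, where $S_1$ collects the modes with $\gamma_k=\gamma$. The other modes have $\gamma_k\ge2\gamma$. For some constant $C_0$,
\begin{equation}\label{low}
4\alpha H\le C_0(S_1+S_2)+\mathcal I/2+C\log n .
\end{equation}
Let a tame density evolve under the semi-group, and let a dot denote $\gamma^{-1}\frac d{dt}$. We have $Q(Y_k^2)=2Y_kQY_k+2\Gamma Y_k$. So Lemma \ref{lm:BG} and (\ref{linear}) give
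\[
\dot S_1=-2\alpha S_1+o(\mathcal I),\qquad \dot S_2\le-4\alpha S_2+o(\mathcal I),\qquad\dot H=-\mathcal I+\log n .
\]
By (\ref{low}), the quantity $Z:=H+C_0S_2/\alpha$ satisfies $\dot Z\le-3\alpha Z-\mathcal I/3+C_0S_1+C\log n$. Fix $0<\sigma<1\wedge(\alpha/C_0)$ and put $\Lambda_\pm:=S_1\pm\sigma Z$. For large $N$, the term $\sigma\mathcal I/3$ absorbs the error in $\dot S_1$, and
\begin{equation}\label{cone}
\dot\Lambda_+\le-(2\alpha-C_0\sigma)\Lambda_++C\log n,\qquad
\dot\Lambda_-\ge-(2\alpha+C_0\sigma)\Lambda_--C\log n .
\end{equation}

\emph{Upper bound.} Theorem \ref{th:harnack}, applied to a solution minus its current minimum, shows that $\max h_t-\min h_t$ is at least halved every $\tau$ units of time. By (\ref{rep}), any initial law therefore satisfies $f_{j\tau}\le(1+2^{1-j})^m$ for all integers $j\ge1$. With $j=\lceil\log\log n\rceil$ and a suitable $(\varepsilon_N)$, this density is tame, and it has $\Lambda_+=O(n)$. By (\ref{cone}), we have $H=O(\log n)$ after an additional time $\frac{\log n}{(2\alpha-C_0\sigma)\gamma}$. Proposition \ref{pr:ent} then makes the entropy small within a further time $O(\gamma^{-1}\log\log n)$.

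\emph{Lower bound.} Start from $f\propto e^{\lambda Y_1}$ with $\lambda:=\sqrt n/\log n$, which is tame for a suitable $(\varepsilon_N)$. By regularity and (\ref{linear}),
\[
\lambda\gamma\,\EE_f[\alpha Y_1+W_1]=\cE(f,\log f)\asymp\EE_f[\Gamma\log f]\asymp\lambda^2\gamma .
\]
Thus $\mathcal I\asymp\lambda^2$, and Lemma \ref{lm:BG} gives $\EE_f[Y_1]\asymp\lambda$. Consequently $S_1\ge c\lambda^2$ and $Z\le CH\le C\lambda^2$, so that $\Lambda_-\ge c\lambda^2$ if $\sigma$ is small. At time $t=\frac{(1-\sigma)\log n}{(2\alpha+C_0\sigma)\gamma}$, (\ref{cone}) gives
\[
S_1\ge\Lambda_-\ge c\,n^\sigma/\log^2n-C\log n\longrightarrow\infty .
\]
Lemma \ref{lm:test}, applied to one of the modes in $S_1$, yields $\tmix\ge t-\tau$.

Letting $\sigma\to0$, we conclude that $\tmix\sim\frac{\log n}{2\alpha\gamma}$. Theorem \ref{th:main} extends this to $\tmix(\varepsilon)$.
\end{proof}

\end{document}
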